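\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\uH}{\overline H}
\newcommand{\lH}{\underline H}
\newcommand{\eps}{\varepsilon}
\newcommand{\dz}{\,{\rm d}z}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Capacitability and resolutivity for the $p$-parabolic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

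\begin{abstract}
We study Borel sets and Borel boundary data in the potential theory of the $p$-parabolic equation. We prove that in an arbitrary bounded open set every bounded semicontinuous function and every two-valued Borel function is resolutive. For $p\neq2$ we construct a three-valued Borel function that is not. Both results hold for the $p$-Laplace equation as well, so Brelot's resolutivity theorem fails for $p$-harmonic functions, already in the disc. We also prove that compactly contained Borel sets are capacitable for the nonlinear parabolic capacity.
\end{abstract}

\maketitle

\section{Introduction}

Borel sets enter classical potential theory through two theorems. By Choquet's theorem \cite{Ch}, the capacity of a Borel set can be computed from the inside with compact sets and from the outside with open sets. By Brelot's theorem \cite{Br}, every bounded Borel function on the boundary of a bounded open set is resolutive, that is, its upper and lower Perron solutions agree. The first is applied through strong subadditivity, and the second rests on integration against harmonic measure. We ask what remains of them for the $p$-parabolic equation
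\begin{equation}\label{eq}
u_t-\dive(|\nabla u|^{p-2}\nabla u)=0,\qquad 1<p<\infty,
\end{equation}
and for its stationary version, the $p$-Laplace equation.

For the $p$-Laplace equation, continuous functions are resolutive by \cite{Ki}, and bounded semicontinuous functions are resolutive if all boundary points are regular, see \cite[Chapter 9]{HKM}. Sobolev data and their perturbations are treated in \cite{BBS} and \cite[Chapter 10]{BB}. Whether all bounded Borel functions are resolutive is an old question. To our knowledge it has remained open even in the disc, and even for characteristic functions. The classical tools do not apply, because Llorente, Manfredi and Wu \cite{LMW}, building on Wolff \cite{Wo}, showed that $p$-harmonic measure is neither subadditive nor a Choquet capacity. For \eqref{eq} the Perron method was developed in \cite{KL} and \cite{BBGP}. The resolutivity of continuous data in arbitrary bounded open sets was proved only recently by Avelin and Parviainen \cite{AP}, together with a Wiener criterion.

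The nonlinear parabolic capacity associated with \eqref{eq} was introduced in \cite{KKKP} and compared with variational capacities in \cite{AKP} and \cite{MS}. Avelin and Saari \cite{AS} identified the interior polar sets with the \emph{capacitable} sets of zero capacity, and asked whether every Borel set is capacitable.

In this paper we answer both questions. Bounded semicontinuous functions and Borel functions with \emph{two} values are resolutive in every bounded open set, see Theorem \ref{thm:res}. For every $p\ne2$ and $n\ge2$ there is a Borel function with \emph{three} values that is not resolutive, see Theorem \ref{thm:non}. These statements hold for \eqref{eq} and for the $p$-Laplace equation. The question of Avelin and Saari has a positive answer, see Theorem \ref{thm:cap}.

In Section \ref{s:diff} we prove an energy inequality for the difference of a subsolution and a supersolution, and derive from it a compactness principle. This is our substitute for linearity.

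In Section \ref{s:cap} we use the principle to prove capacitability.

In Section \ref{s:loc} we use it to approximate the Dirichlet problem by a chain of problems in shrinking balls.

In Section \ref{s:res} we turn the chain into an infinite game and apply Martin's theorem on Borel determinacy \cite{M1}. The game is a variant of the auxiliary game in Martin's work on Blackwell games \cite{M2}. Determinacy has been used earlier in connection with tug-of-war in \cite{PSSW}.

Finally, Section \ref{s:non} contains the counterexample. It combines the null sets of \cite{LMW} with rapidly oscillating data in the manner of \cite{Wo}.

\section{Preliminaries}

\subsection{The equation}\label{ss:eq}
We write $z=(x,t)\in\R^{n+1}$, and $B(z,r)$ is a Euclidean ball in $\R^{n+1}$. The operators $\nabla$ and $\dive$ act in $x$. Let $p'=p/(p-1)$ and $A(\xi)=|\xi|^{p-2}\xi$. With $g=|\xi|+|\xi'|>0$ we have
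\begin{equation}\label{mono}
(A(\xi)-A(\xi'))\cdot(\xi-\xi')\ge c\,g^{p-2}|\xi-\xi'|^2,\qquad |A(\xi)-A(\xi')|\le Cg^{p-2}|\xi-\xi'|.
\end{equation}

A function $u\in L^p_{\rm loc}$ with $\nabla u\in L^p_{\rm loc}$ is a weak supersolution if $\partial_tu\ge\dive A(\nabla u)$ in the sense of distributions. The difference of the two sides is its Riesz measure $\mu_u$. A continuous weak solution is called $p$-parabolic. A function $u$ with values in $(-\infty,\infty]$ is \emph{superparabolic} if it is lower semicontinuous, finite on a dense set, and obeys the comparison principle with $p$-parabolic functions in space-time boxes. It is subparabolic if $-u$ is superparabolic. We need the following standard facts.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} Bounded superparabolic functions are weak supersolutions \cite{KiLi,KKP,GKM}.
\item\label{P2} A uniformly bounded family of $p$-parabolic functions is locally equicontinuous \cite{DiB}.
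\item\label{P3} Let $u$ be superparabolic in $\Theta$ and $v$ superparabolic in an open set $D\subset\Theta$. If the function that equals $\min\{u,v\}$ in $D$ and $u$ in $\Theta\setminus D$ is lower semicontinuous, then it is superparabolic \cite{BBGP}.
\end{enumerate}

\subsection{Perron solutions}\label{ss:perron}
Let $\Theta\subset\R^{n+1}$ be bounded and open, and let $f\colon\partial\Theta\to\R$ be bounded.

\begin{definition}
An \emph{upper function} for $f$ is a superparabolic function $u$ in $\Theta$ that is bounded below and satisfies $\liminf_{\Theta\ni z\to\zeta}u(z)\ge f(\zeta)$ for every $\zeta\in\partial\Theta$. The upper Perron solution $\uH_\Theta f$ is the infimum of all upper functions. Lower functions and $\lH_\Theta f$ are defined symmetrically. If $\lH_\Theta f=\uH_\Theta f$, then $f$ is \emph{resolutive}, and we write $H_\Theta f$ for the common value.
\end{definition}

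Both Perron solutions are $p$-parabolic, and $\lH_\Theta f\le\uH_\Theta f$, see \cite{KL,BBGP}. After truncation, upper and lower functions take their values in $[\inf f,\sup f]$.

\begin{theorem}[{\cite[Theorem 1.3]{AP}}]\label{thm:AP}
Let $1<p<\infty$ and let $\Theta$ be a bounded open set. Then every $f\in C(\partial\Theta)$ is resolutive.
\end{theorem}

\begin{lemma}\label{lem:unif}
If $K\subset\Theta$ is compact and $\delta>0$, then there is an upper function $u$ with $u\le\uH_\Theta f+\delta$ on $K$. The symmetric statement holds for lower functions.
\end{lemma}

\begin{proof}
For $z\in K$ take an upper function that is smaller than $\uH_\Theta f+\delta$ at $z$. Its Poisson modification \cite{KL} in a box around $z$ is a smaller upper function, continuous near $z$. It therefore satisfies the same inequality near $z$. Cover $K$ by finitely many such neighborhoods and take the minimum.
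\end{proof}

\begin{remark}\label{rem:ell}
For the $p$-Laplace equation in a bounded open subset of $\R^n$, the counterparts of the facts above are in \cite[Chapters 6, 7 and 9]{HKM}. Sections \ref{s:diff}, \ref{s:loc} and \ref{s:res} use no other property of the equation. They apply word for word to the $p$-Laplace equation once the variable $t$ and all time derivatives are deleted.
\end{remark}

\subsection{Capacity and capacitability}
When we discuss capacity we assume, as in \cite{AS}, that $p>2$ and that $\Omega\subset\R^n$ is a bounded smooth domain. Let $\Omega_\infty=\Omega\times(0,\infty)$. The nonlinear parabolic capacity of $E\subset\Omega_\infty$ is
\[
\capa(E)=\sup\{\mu(\Omega_\infty):\spt\mu\subset E,\ 0\le u_\mu\le1\},
\]
where $u_\mu$ is a weak supersolution with Riesz measure $\mu$ and zero values on the parabolic boundary. The outer capacity $\overline{\capa}(E)$ is the infimum of $\capa(U)$ over open sets $U\supset E$.

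\begin{definition}
A set $E\Subset\Omega_\infty$ is \emph{capacitable} if
\[
\overline{\capa}(E)=\capa(E)=\sup\{\capa(K):K\subset E\text{ compact}\}.
\]
\end{definition}

The balayage $\widehat R_E$ is the lower semicontinuous regularization of the infimum of all superparabolic functions $u\ge1_E$ in $\Omega_\infty$. The following facts are from \cite{KKKP} and \cite{KKP}; see also \cite[Section 2]{AS}.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} If $K$ is compact, then $\widehat R_K$ is superparabolic in $\Omega_\infty$ and $p$-parabolic outside $K$. Its Riesz measure has total mass $\capa(K)$.
\item\label{C2} Compact sets and open sets $U\Subset\Omega_\infty$ are capacitable.
\item\label{C3} A uniformly bounded sequence of weak supersolutions has a subsequence that converges almost everywhere. The limit is a weak supersolution, and the Riesz measures converge weakly.
\end{enumerate}

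\subsection{Useful results}
We begin with a chain rule for differential inequalities.

\begin{lemma}\label{lem:chain}
Let $f_1,\dots,f_m$ be bounded, with $\nabla f_j\in L^p_{\rm loc}$ and
\[
\partial_tf_j\le\dive X_j+h_j,\qquad X_j\in L^{p'}_{\rm loc},\quad h_j\in L^1_{\rm loc}.
\]
Let $\Gamma$ be $C^2$ on a closed box containing the range of $f=(f_1,\dots,f_m)$. Assume that for each $j$ either $\Gamma_j=\partial_j\Gamma\ge0$ on the box, or the $j$th inequality is an equality. Then
\[
\partial_t\Gamma(f)\le\dive\sum_j\Gamma_j(f)X_j+\sum_j\bigl(\Gamma_j(f)h_j-\nabla[\Gamma_j(f)]\cdot X_j\bigr).
\]
\end{lemma}

\begin{proof}
After mollification in space and time the claim holds pointwise. Along a subsequence the mollified $f_j$ converge boundedly almost everywhere, while $\nabla f_j$, $X_j$ and $h_j$ converge strongly in their spaces. Hence all terms pass to the limit.
\end{proof}

\begin{theorem}[{\cite{M1}, \cite[Theorem 20.5]{Ke}}]\label{thm:martin}
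Suppose that two players alternately choose elements of a set, subject to given rules, and that a player with no legal move loses. Suppose that the infinite plays won by the first player form a Borel set in the product of the discrete topologies. Then one of the players has a winning strategy.
\end{theorem}

\begin{theorem}[\cite{LMW}]\label{thm:LMW}
Let $1<p<\infty$, $p\ne2$. Then $\R$ is the union of finitely many sets $E_i$ of $p$-harmonic measure zero in the upper half-plane. That is, for each $i$ there are nonnegative $p$-superharmonic functions whose lower limits are at least $1$ on $E_i$ and whose values at $(0,1)$ are arbitrarily small.
\end{theorem}

\section{Differences of solutions}\label{s:diff}

The difference of two solutions satisfies a linear equation whose coefficients depend on their gradients, and for rough boundary data these coefficients are not under control. We first show that a slightly weighted power of the difference satisfies an inequality with universal constants. Put
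\[
q=1+\max\{p,p'\},\qquad e(\Phi,X)=|\nabla\Phi|^p+|X|^{p'},
\]
and
\[
\Gamma(a,b)=\bigl(1+\kappa(a^2+b^2)\bigr)(a-b)_+^q.
\]

\begin{lemma}\label{lem:diss}
There are $\kappa,c_0>0$, depending only on $p$, with the following property. Let $u$ be subparabolic and $v$ superparabolic in an open set $D$, with $|u|,|v|\le2$. Then $\Phi=\Gamma(u,v)$ satisfies $0\le\Phi\le1/c_0$ and $\nabla\Phi\in L^p_{\rm loc}(D)$. Moreover, there is $X\in L^{p'}_{\rm loc}(D)$, vanishing where $\Phi=0$, such that
\begin{equation}\label{diss}
\partial_t\Phi-\dive X+c_0\,e(\Phi,X)\le0\quad\text{in }D.
\end{equation}
\end{lemma}

We call any function $\Phi$ with these properties \emph{dissipative} in $D$.

\begin{proof}
Let $w=(u-v)_+$, $m=1+\kappa(u^2+v^2)$ and $g=|\nabla u|+|\nabla v|$. The partial derivatives of $\Gamma$ at $(u,v)$ are
\[
\Gamma_1=2\kappa uw^q+qmw^{q-1},\qquad\Gamma_2=2\kappa vw^q-qmw^{q-1}.
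\]
If $\kappa\le1/16$, then $\Gamma_1\ge0\ge\Gamma_2$ on $[-2,2]^2$. By \ref{P1} and Lemma \ref{lem:chain}, applied to $u$ and $-v$, we have $\partial_t\Phi\le\dive X-Z$. Here $X=\Gamma_1A(\nabla u)+\Gamma_2A(\nabla v)$ and
\begin{align*}
Z={}&2\kappa w^q(|\nabla u|^p+|\nabla v|^p)+q(q-1)mw^{q-2}(A(\nabla u)-A(\nabla v))\cdot\nabla w\\
&+qw^{q-1}\bigl[2\kappa(uA(\nabla u)+vA(\nabla v))\cdot\nabla w+(A(\nabla u)-A(\nabla v))\cdot\nabla m\bigr].
\end{align*}
Since $|\nabla m|\le C\kappa g$, \eqref{mono} and Young's inequality give
\[
Z\ge c\kappa w^qg^p+cw^{q-2}g^{p-2}|\nabla w|^2-C\kappa w^{q-1}g^{p-1}|\nabla w|\ge(c\kappa-C'\kappa^2)w^qg^p.
\]
Fix $\kappa$ so small that the last coefficient is positive. We have $|\nabla\Phi|\le Cw^{q-1}g$ and $|X|\le Cw^{q-1}g^{p-1}$. As $w\le4$ and both $(q-1)p$ and $(q-1)p'$ are at least $q$, it follows that $e(\Phi,X)\le Cw^qg^p$.
\end{proof}

In the rest of this section $\Theta$ is a fixed bounded open set. The following functions will serve as cutoff functions.

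\begin{definition}
Let $\Lambda\ge1$. A function $\Psi\colon\R^{n+1}\to[0,\Lambda]$ with $\nabla\Psi\in L^p$ is \emph{$\Lambda$-admissible} if there is $G\in L^{p'}$ such that $\Psi$ and $G$ have compact support in $\Theta$ and
\begin{equation}\label{adm}
\partial_t\Psi-\dive G+\Lambda^{-1}e(\Psi,G)\le\Lambda\quad\text{in }\R^{n+1}.
\end{equation}
\end{definition}

Since $e$ is convex, $\Lambda$-admissibility is preserved by convex combinations and by mollification at a small enough scale. Sums and positive multiples are admissible with a controlled constant. Testing \eqref{adm} with a function equal to $1$ on $\overline\Theta$ gives
\begin{equation}\label{admbound}
\int e(\Psi,G)\dz\le C(\Theta)\Lambda^2.
\end{equation}

Let $S$ be the $q$th power of a smooth function $\R\to[0,1]$ that is locally constant outside a compact interval. Then $|S'|\le C\min\{S^{1/p},S^{1/p'}\}$. If $\Phi$ is dissipative and $S,S',S''$ are evaluated at a function $\Xi$, Young's inequality therefore gives
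\begin{equation}\label{young}
|S'||\nabla\Xi||X|+|S'||\nabla\Phi||G|+\Phi|S''||\nabla\Xi||G|\le\frac{c_0}2S\,e(\Phi,X)+Ce(\Xi,G).
\end{equation}
The left-hand side vanishes almost everywhere in $\{\Phi=0\}$.

The next lemma says that if an admissible function covers the boundary points where $u$ exceeds $v$, then another one covers the interior points where this happens.

\begin{lemma}\label{lem:ext}
Let $D\Subset\Theta$ be open, and let $u$ be subparabolic and $v$ superparabolic in $D$, both with values in $[0,1]$. Let $\Psi$ be continuous and $\Lambda$-admissible, let $\eta\ge0$ be smooth, and let $0<\tau\le1$. Assume that
\[
\limsup_{D\ni z\to\zeta}(u-v)(z)<\tau\quad\text{whenever }\zeta\in\partial D\text{ and }\Psi(\zeta)+\eta(\zeta)\le1.
\]
Then there is a $\Lambda'$-admissible $\Psi'$ with $\Psi'\ge1$ almost everywhere in $\{u-v>2\tau\}\cap\{\eta=0\}$. The constant $\Lambda'$ depends only on $p,\Theta,\Lambda,\tau$ and $\eta$. If $\Psi=0$, then $\Psi'$ vanishes on $\{u\le v\}$.
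\end{lemma}

\begin{proof}
Let $\Phi=\Gamma(u,v+\tau)$ and $\Xi=\Psi+\eta$. Take $S$ as above, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. Near each point of $\partial D$, either $\Xi>1$ or $\Phi=0$. Hence $\Phi S(\Xi)$ has compact support in $D$, and we extend it by zero.

Let $\Psi''=\Phi S(\Xi)+K\Psi$, where $K$ is so large that $b=K+\Phi S'(\Xi)\ge K/2$. Let $G''=SX+bG$. By Lemma \ref{lem:chain} and \eqref{young},
\[
\partial_t\Psi''-\dive G''\le-\frac{c_0}2S\,e(\Phi,X)+Ce(\Xi,G)+b\Lambda-\frac b\Lambda e(\Psi,G)+\Phi S'\partial_t\eta
\]
in $D$, with $C$ independent of $K$. For $K$ large this yields
\[
\partial_t\Psi''-\dive G''+\frac{c_0}2S\,e(\Phi,X)+e(\Psi,G)\le C'.
\]
The same holds near $\partial D$ and outside $D$, where $(\Psi'',G'')=K(\Psi,G)$. Since $e(\Psi'',G'')\le C'(S\,e(\Phi,X)+e(\Psi,G)+1)$, the function $\Psi''$ is admissible.

On $\{u-v>2\tau\}\cap\{\eta=0\}$, either $\Psi\ge1/2$ or $\Phi S(\Xi)\ge\tau^q$. A multiple of $\Psi''$ therefore has the required properties.
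\end{proof}

We can now prove the compactness principle.

\begin{proposition}\label{prop:key}
For $i=1,2,\dots$ let $\Phi_i$ be dissipative in an open set $D_i\subset\Theta$. Let $\Psi_i$ be $\Lambda$-admissible, with $\Psi_i\ge1$ almost everywhere in $\{\Phi_i>0\}$. If $\spt\Psi_j\subset D_i$ whenever $j<i$, then
\[
\liminf_{i\to\infty}\int_{D_i}\Phi_i^p\dz=0.
\]
\end{proposition}

\begin{proof}
By \eqref{adm}, $\Lambda+\dive G_i-\partial_t\Psi_i$ is a nonnegative measure, and its mass is locally bounded uniformly in $i$. So the mollifications of $\Psi_i$ in $x$ at a fixed scale $\delta$ are bounded in $BV(\R^{n+1})$. By \eqref{admbound} they are within $C\delta$ of $\Psi_i$ in $L^1$. Passing to a subsequence, we may thus assume that $\Psi_i\to\Psi$ in $L^1$, and that $(\nabla\Psi_i,G_i)$ converges weakly in $L^p\times L^{p'}$.

By Mazur's lemma there are finite convex combinations $(\widetilde\Psi_j,\widetilde G_j)$ of the pairs with index at least $j$ such that $(\nabla\widetilde\Psi_j,\widetilde G_j)$ converges strongly. These functions are $\Lambda$-admissible, and $\widetilde\Psi_j\to\Psi$ in $L^1$.

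Take $S$ nondecreasing, equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[1/2,\infty)$. Fix $j$. For large $i$, the function $\Phi_iS(\widetilde\Psi_j)$ has compact support in $D_i$. Apply Lemma \ref{lem:chain} to it, use \eqref{diss}, \eqref{adm} and \eqref{young}, and integrate over $D_i$. We obtain
\[
\int S(\widetilde\Psi_j)\,e(\Phi_i,X_i)\dz\le C\int_{N_{ij}}\bigl(1+e(\widetilde\Psi_j,\widetilde G_j)\bigr)\dz,
\]
where $N_{ij}=\{\Phi_i>0\}\cap\{\widetilde\Psi_j\le1/2\}$. The right-hand side also bounds $\int|\nabla(\Phi_iS(\widetilde\Psi_j))|^p\dz$. Moreover $\Phi_i=\Phi_iS(\widetilde\Psi_j)$ outside $N_{ij}$. Poincar\'e's inequality on time slices now gives
\[
\int_{D_i}\Phi_i^p\dz\le C\int_{N_{ij}}\bigl(1+e(\widetilde\Psi_j,\widetilde G_j)\bigr)\dz.
\]
As $\Psi_i\ge1$ on $N_{ij}$, we have $|N_{ij}|\le2\|\Psi_i-\widetilde\Psi_j\|_{L^1}$. The integrands are equi-integrable in $j$, so we conclude by letting first $i\to\infty$ and then $j\to\infty$.
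\end{proof}

\section{Capacitability}\label{s:cap}

In this section $p>2$. Strong subadditivity is normally used to show that a nearly optimal neighborhood of a set adds little to the capacity of any other neighborhood. We prove this consequence directly.

\begin{lemma}\label{lem:marg}
Let $V\Subset\Omega_\infty$ be open, $E\subset V$ and $\eps>0$. There is an open set $U$ with $E\subset U\subset V$ such that
\[
\capa(U\cup O)\le\capa(O)+\eps\quad\text{for all open $O$ with }E\subset O\subset V.
\]
\end{lemma}

\begin{proof}
Suppose not. Starting from $U_1=V$, we find open sets $O_i$ and $U_{i+1}=U_i\cap O_i$, all between $E$ and $V$, such that $\capa(U_i\cup O_i)>\capa(O_i)+\eps$.

Let $v_i$ be the increasing limit of $\widehat R_K$ as the compact sets $K$ and their interiors exhaust $O_i$. Then $v_i$ is superparabolic and $v_i=1$ in $O_i$. By \ref{C1}--\ref{C3} its Riesz measure has mass $\capa(O_i)$. Choose a compact $K_i\subset U_i\cup O_i$ so large that $u_i=\widehat R_{K_i}$ satisfies
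\[
\capa(K_i)>\capa(O_i)+\eps,\qquad\int_{\Omega\times(0,i)}(v_i-u_i)_+\dz\le\frac1i.
\]
Along a subsequence $u_i\to u$ and $v_i\to v$ almost everywhere, with $u\ge v$. All the Riesz measures are supported in $\overline V$, so \ref{C3} gives $\mu_u(\Omega_\infty)\ge\mu_v(\Omega_\infty)+\eps$. We reach a contradiction by showing that $u\le v+\delta$ for every $\delta\in(0,1)$.

Let $w$ solve $-\dive A(\nabla w)=1$ in $\Omega$ with zero boundary values, and choose $t_0>0$ with $V\subset\{t>t_0\}$. For large $C$ the function $C(1+t)^{-1/(p-2)}w(x)1_{\{t>t_0\}}$ is superparabolic and at least $1$ on $V$, so it majorizes every $u_i$. Hence all the sets $\{u_i>\delta\}$ lie in one compact set $K_\delta\subset\Omega_\infty$. Fix open sets with $K_\delta\subset D\Subset\Theta\Subset\Omega_\infty$.

The function $\Phi_i=\Gamma(u_i,v_i+\delta)$ is dissipative outside $K_i$ and vanishes in $O_i$. It is therefore dissipative in $D_i=\Theta\setminus(K_i\setminus O_i)$.

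Apply Lemma \ref{lem:ext} in $D$ to the pair $(1,v_i)$, with $\Psi=0$, $\tau=\delta/2$ and a fixed $\eta$ that equals $0$ on $K_\delta$ and $2$ on $\partial D$. We get functions $\Psi_i$, admissible with a common constant, that vanish in $O_i$ and are at least $1$ almost everywhere in $\{\Phi_i>0\}$.

If $j<i$, then $K_i\setminus O_i\subset U_i\subset O_j$, and so $\spt\Psi_j\subset D_i$. Since $\Phi_i=0$ outside $D_i$ only up to the set $K_i\setminus O_i$, it remains to account for that set. By the construction in Lemma \ref{lem:ext}, $\Psi_i\ge1$ almost everywhere in $\{u_i>v_i+\delta\}$, also on $K_i\setminus O_i$, while $\Psi_j=0$ there for $j<i$. The $\Psi_i$ have an $L^1$-convergent subsequence, as in the proof of Proposition \ref{prop:key}. Along it the measure of $(K_i\setminus O_i)\cap\{u_i>v_i+\delta\}$ tends to zero. Proposition \ref{prop:key}, applied to this subsequence, now shows that $\Gamma(u,v+\delta)=0$ almost everywhere.
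\end{proof}

\begin{theorem}\label{thm:cap}
Let $p>2$. The outer capacity $\overline{\capa}$ is a Choquet capacity on every open set $V\Subset\Omega_\infty$. Every analytic set $E\Subset\Omega_\infty$, and in particular every such Borel set, is capacitable.
\end{theorem}

\begin{proof}
The outer capacity is monotone, finite and outer regular on subsets of $V$. We check that it is continuous along an increasing sequence $E_j\subset V$. Let $U_j\supset E_j$ be given by Lemma \ref{lem:marg} with $2^{-j}\eps$. If $O\subset V$ is an open set containing $E_m$, then $m$ applications of the lemma give
\[
\capa(U_1\cup\dots\cup U_m)\le\capa(U_1\cup\dots\cup U_m\cup O)\le\capa(O)+\eps.
\]
Take the infimum over $O$ and let $m\to\infty$. By \ref{C2},
\[
\overline{\capa}\Bigl(\bigcup_jE_j\Bigr)\le\capa\Bigl(\bigcup_jU_j\Bigr)\le\lim_{m\to\infty}\overline{\capa}(E_m)+\eps.
\]
Thus $\overline{\capa}$ is a Choquet capacity. By Choquet's theorem \cite[Theorem 30.13]{Ke} and \ref{C2}, an analytic set $E\subset V$ satisfies $\overline{\capa}(E)=\sup\capa(K)\le\capa(E)$, where $K\subset E$ is compact. The reverse inequality is trivial.
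\end{proof}

The capacitability hypothesis can now be removed from the results in \cite[Sections 3 and 4]{AS}.

\begin{corollary}
A Borel set $E\Subset\Omega_\infty$ has zero capacity if and only if it is an interior polar set in the sense of \cite{AS}, and if and only if $\widehat R_E\equiv0$.
\end{corollary}

\section{Localization}\label{s:loc}

We return to the range $1<p<\infty$. Fix a bounded open set $\Theta$, a point $z_0\in\Theta$ and $\eps\in(0,1)$. Put $\eps_k=2^{-k}\eps$ and $r_k=3\cdot2^{-k}\diam\Theta$.

For $k\ge0$ choose a finite set $Y_k\subset\partial\Theta$ such that the balls $B(y,r_k/2)$, $y\in Y_k$, cover $\partial\Theta$. We take $Y_0$ to be a single point. For $y\in Y_k$ fix continuous functions $\vartheta_{k,y}$ and $\chi_{k,y}$ with values in $[0,1]$ as follows. The function $\vartheta_{k,y}$ is supported in $B(y,r_k)$, and $\sum_y\vartheta_{k,y}=1$ within distance $r_k/2$ of $\partial\Theta$. The function $\chi_{k,y}$ equals $1$ in $B(y,3r_k)$ and $0$ outside $B(y,4r_k)$.

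By an \emph{exhaustion} we mean open sets $z_0\in\Theta_1\Subset\Theta_2\Subset\dots\Subset\Theta$ such that $\Theta_k$ contains all points of $\Theta$ at distance at least $r_k/2$ from $\partial\Theta$. Let $\Sigma_0=\{z_0\}$ and $\Sigma_k=\partial\Theta_k$, and let $\mathcal C_k$ be the set of continuous functions $\Sigma_k\to[0,1]$. Put
\[
D_{k,y}=\Theta_{k+1}\cap B(y,4r_k),
\]
disregarding the sets that are empty. For $\phi\in\mathcal C_{k+1}$ and $\sigma\in\{0,1\}$, Theorem \ref{thm:AP} allows us to define
\[
L^\sigma_{k,y}\phi=H_{D_{k,y}}\bigl(\chi_{k,y}\phi+(1-\chi_{k,y})\sigma\bigr),\qquad T^\sigma_k\phi=\sum_{y\in Y_k}\vartheta_{k,y}L^\sigma_{k,y}\phi\quad\text{on }\Sigma_k.
\]
Thus $T^\sigma_k\colon\mathcal C_{k+1}\to\mathcal C_k$ solves the Dirichlet problem with the distant data replaced by $\sigma$. The maximum principle and \ref{P2} give the following properties.
\begin{enumerate}[label=(T\arabic*)]
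\item\label{T1} If $\phi\le\phi'+a$ with $a\ge0$, then $T^\sigma_k\phi\le T^\sigma_k\phi'+a$. Moreover $T^0_k0=0$, $T_k^0(1-\phi)=1-T_k^1\phi$ and $T_0^0=T_0^1$.
\item\label{T2} The range of $T_k^\sigma$ is equicontinuous.
\item\label{T3} The value $T_k^\sigma\phi(z)$ depends only on the values of $\phi$ in $B(z,5r_k)$. If $\varphi\colon\R^{n+1}\to[0,1]$ is $\lambda$-Lipschitz, then $T^1_k\varphi\ge\varphi-5\lambda r_k$ on $\Sigma_k$.
\end{enumerate}

At an individual point of $\Sigma_k$ the distant data may matter a great deal, since $\Theta$ need not be regular. The next proposition shows that they matter little when seen from $\Sigma_{k-1}$, uniformly over all data.

\begin{proposition}\label{prop:loc}
There is an exhaustion such that
\begin{equation}\label{loc}
T^0_{k-1}T^1_k\phi\le T^0_{k-1}T^0_k\phi+\eps_k\quad\text{for all }k\ge1\text{ and }\phi\in\mathcal C_{k+1}.
\end{equation}
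\end{proposition}

\begin{proof}
Assume that the sets with index less than $k$ have been chosen. We claim that $\Theta_k$ can be chosen so that \eqref{loc} holds for every choice of $\Theta_{k+1}$. Suppose not, and put $\delta=\eps_k/11$.

Let $\Theta^i\uparrow\Theta$ be a sequence of possible choices of $\Theta_k$. For each $i$ there are a choice of $\Theta_{k+1}$ and a function $\phi_i$ that violate \eqref{loc}. Write $\psi_i^\sigma=T^\sigma_k\phi_i$, which is a function on $\partial\Theta^i$. Along a subsequence there are a fixed $y'\in Y_{k-1}$ and points $z_i\to z_\infty$ in $\Sigma_{k-1}\cap\overline B(y',r_{k-1})$ such that the functions $h_i^\sigma=L^0_{k-1,y'}\psi_i^\sigma$ satisfy $h_i^1(z_i)-h_i^0(z_i)>11\delta$. These functions are $p$-parabolic in $D^i=\Theta^i\cap B(y',4r_{k-1})$. By \ref{P2} there is a closed ball $B_*$ around $z_\infty$ such that, for large $i$,
\begin{equation}\label{gap}
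h^1_i-h^0_i>10\delta\quad\text{on }B_*\subset D^i.
\end{equation}

We first cover the set where $\psi_i^1$ and $\psi_i^0$ differ. Fix $i$ and $y\in Y_k$. Let $N$ be a compact neighborhood of $\partial\Theta^i\cap\overline B(y,r_k)$ in $D_{k,y}\cap B(y,2r_k)$. By Lemma \ref{lem:unif}, choose a lower function $u$ for the data of $L^1_{k,y}\phi_i$ and an upper function $v$ for the data of $L^0_{k,y}\phi_i$, each within $\delta/2$ of the corresponding solution on $N$.

The two data agree in $B(y,3r_k)$. So Lemma \ref{lem:ext} applies with $\Psi=0$, $\tau=\delta$ and a fixed $\eta$ equal to $0$ in $B(y,2r_k)$ and to $2$ outside $B(y,3r_k)$. The resulting function is at least $1$ almost everywhere in the open set
\[
\operatorname{int}N\cap\{L^1_{k,y}\phi_i-L^0_{k,y}\phi_i>3\delta\}.
\]
As $y$ varies, these open sets cover the compact set $\{\psi^1_i-\psi^0_i\ge4\delta\}$. We add the functions over $y\in Y_k$, mollify, and multiply by $2$. This gives a continuous $\Lambda$-admissible $\Psi_i$, with $\Lambda$ independent of $i$, such that
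\[
\psi^1_i-\psi^0_i<4\delta\quad\text{on }\partial\Theta^i\cap\{\Psi_i\le1\}.
\]

Next choose in $D^i$ a lower function $u_i$ for the data of $h_i^1$ and an upper function $v_i$ for the data of $h_i^0$, each within $\delta/2$ of the corresponding solution on $B_*$. Both data vanish on $\partial B(y',4r_{k-1})$. So Lemma \ref{lem:ext} applies with $\Psi=\Psi_i$, $\eta=0$ and $\tau=4\delta$. It gives $\Lambda'$-admissible functions $\Psi_i'$ that are at least $1$ almost everywhere in $\{\Phi_i>0\}$, where $\Phi_i=\Gamma(u_i,v_i+8\delta)$.

The function $\Phi_i$ vanishes near $\partial B(y',4r_{k-1})$, so its extension by zero is dissipative in $\Theta^i$. After passing to a subsequence we have $\spt\Psi_j'\subset\Theta^i$ for $j<i$, and Proposition \ref{prop:key} applies. But $\Phi_i\ge\delta^q$ on $B_*$ by \eqref{gap}, a contradiction.
\end{proof}

We fix such an exhaustion. Let $\varphi\colon\R^{n+1}\to[0,1]$ be $\lambda$-Lipschitz. By \ref{T1} and \ref{T3}, the sequence $T^1_k\cdots T^1_m\varphi$ increases in $m$ up to summable errors. By \ref{T2} it converges uniformly to a function $u_k[\varphi]\in\mathcal C_k$, and
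\begin{equation}\label{uk}
u_k[\varphi]=T^1_ku_{k+1}[\varphi],\qquad u_k[\varphi]\ge\varphi-10\lambda r_k.
\end{equation}
By the symmetry in \ref{T1}, both limits
\[
I^\sigma(\varphi)=\lim_{m\to\infty}T^\sigma_0\cdots T^\sigma_m\varphi(z_0)
\]
exist, and $I^0(\varphi)=1-I^1(1-\varphi)$. Replacing $T^1_k$ by $T^0_k$ successively for $k=1,2,\dots$ and using \eqref{loc}, we get
\begin{equation}\label{I01}
I^1(\varphi)\le I^0(\varphi)+\eps.
\end{equation}

The local solutions can be pasted into upper and lower functions.

\begin{lemma}\label{lem:paste}
Let $\varphi_j\colon\R^{n+1}\to[0,1]$ be Lipschitz functions that converge to $g$ on $\partial\Theta$. If the sequence is nondecreasing, then $\uH_\Theta g(z_0)\le\lim_jI^1(\varphi_j)$. If it is nonincreasing, then $\lH_\Theta g(z_0)\ge\lim_jI^0(\varphi_j)$.
\end{lemma}

\begin{proof}
By symmetry it suffices to prove the first claim. By \ref{T2}, the functions $u_k[\varphi_j]$ increase uniformly to some $u_k\in\mathcal C_k$, and $u_k=T_k^1u_{k+1}$. Fix $\delta>0$. Choose upper functions $v_{k,y}$ for the data of $L^1_{k,y}u_{k+1}$ that are within $2^{-k}\delta$ of this solution on $\Sigma_k\cap\overline B(y,r_k)$. Let $w_{k,y}=v_{k,y}+2^{-k}\delta$ in $D_{k,y}$ and $w_{k,y}=\infty$ elsewhere. Define
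\[
W_k=\min\Bigl\{1,\inf_{l\ge k,\ y\in Y_l}w_{l,y}\Bigr\}\quad\text{in }\Theta.
\]
Since $u_k$ is a convex combination of the functions $L^1_{k,y}u_{k+1}$, we have
\begin{equation}\label{Wk}
W_k\le u_k+2^{1-k}\delta\quad\text{on }\Sigma_k.
\end{equation}

At a point $z\in\partial D_{k,y}$, the lower limit of $w_{k,y}$ is at least $u_{k+1}(z)+2^{-k}\delta$ if $z\in\Sigma_{k+1}$, and at least $1$ otherwise. In both cases it is at least $W_{k+1}(z)$. On any open set compactly contained in $\Theta$ we have $W_k=1$ for large $k$. Downward induction with \ref{P3} now shows that $W_0$ is superparabolic.

Let $\lambda_j$ be the Lipschitz constant of $\varphi_j$. By \eqref{uk} and the minimum principle, $w_{k,y}\ge\varphi_j-13\lambda_jr_k$ in $D_{k,y}$. As $z\to\zeta\in\partial\Theta$, the condition $z\in D_{k,y}$ forces $k\to\infty$. Hence $\liminf_{z\to\zeta}W_0(z)\ge\varphi_j(\zeta)$ for every $j$, and $W_0$ is an upper function for $g$. By \eqref{Wk}, $W_0(z_0)\le\lim_jI^1(\varphi_j)+2\delta$.
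\end{proof}

\section{Resolutivity}\label{s:res}

We keep the notation of Section \ref{s:loc} and replace the sets $\Sigma_k$ by finite sets. By \ref{T2}, for $k\ge1$ there is $\varrho_k\le r_k$ such that the functions in the range of $T^0_k$ vary by at most $\eps_k$ over distances up to $\varrho_k$. Choose a finite set $Z_k\subset\Sigma_k$ such that the balls $B(z,\varrho_k)$, $z\in Z_k$, cover $\Sigma_k$. Let $J_k\colon[0,1]^{Z_k}\to\mathcal C_k$ be the interpolation by a partition of unity subordinate to these balls.

A \emph{node} of depth $k$ is a sequence $s=(z_0,\dots,z_k)$ with $z_i\in Z_i$ and $|z_i-z_{i-1}|\le6r_{i-1}$ for $1\le i\le k$. The nodes form a finitely branching tree with root $s_0=(z_0)$. Its infinite branches form a compact space. Each branch $\beta$ has a limit $\pi(\beta)\in\partial\Theta$, and $|\pi(\beta)-z_k|\le12r_k$. In particular $\pi$ is continuous.

Let $a$ be a function from the children of $s$ to $[0,1]$. Extend it arbitrarily to $Z_{k+1}$ and put
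\[
\E_sa=T_k^0(J_{k+1}a)(z_k).
\]
By \ref{T3} this does not depend on the extension. The functional $\E_s$ is monotone and $1$-Lipschitz in the supremum norm, and $\E_s0=0$.

\begin{lemma}\label{lem:tree}
Let $\varphi\colon\R^{n+1}\to[0,1]$ be Lipschitz and let $\nu$ be a function from the nodes to $[0,1]$. Below, the maxima are taken over the nodes $s=(z_0,\dots,z_m)$ of depth $m$.
\begin{enumerate}[label=(\roman*)]
\item If $\nu(s)\le\E_s\nu$ for all $s$, and $\max(\nu(s)-\varphi(z_m))_+\to0$ as $m\to\infty$, then $\nu(s_0)\le I^0(\varphi)+\eps$.
\item If $\nu(s)\ge\E_s\nu-\eps_{k+1}$ for all $k$ and all $s$ of depth $k$, and $\max(\varphi(z_m)-\nu(s))_+\to0$ as $m\to\infty$, then $I^0(\varphi)\le\nu(s_0)+2\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $m$. For $s$ of depth $k\le m$ put $\gamma(s)=T^0_k\cdots T^0_{m-1}\varphi(z_k)$, so that $\gamma(s)=\varphi(z_m)$ if $k=m$. By the choice of $\varrho_{k+1}$, we have $|\gamma(s)-\E_s\gamma|\le\eps_{k+1}$ for $k<m-1$. For $k=m-1$ the error is at most $\lambda r_m$, where $\lambda$ is the Lipschitz constant of $\varphi$. Compare $\nu$ with $\gamma$ by downward induction on the depth, and let $m\to\infty$.
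\end{proof}

\begin{theorem}\label{thm:res}
Let $1<p<\infty$ and let $\Theta\subset\R^{n+1}$ be bounded and open. Then every bounded semicontinuous function on $\partial\Theta$, and every Borel function on $\partial\Theta$ with at most two values, is resolutive. For a Borel set $E\subset\partial\Theta$,
\[
H_\Theta1_E=\sup_KH_\Theta1_K=\inf_OH_\Theta1_O,
\]
where $K\subset E$ is compact and $O\supset E$ is relatively open. The same holds for the $p$-Laplace equation in any bounded open subset of $\R^n$.
\end{theorem}

\begin{proof}
Equation \eqref{eq} is invariant under adding constants and under $u\mapsto\lambda^{-1}u(x,\lambda^{2-p}t)$. Since $\Theta$ is arbitrary, it suffices to treat semicontinuous functions with values in $[0,1]$ and characteristic functions.

Let $g$ be lower semicontinuous, and take Lipschitz functions $\varphi_j$ that increase to $g$ on $\partial\Theta$. Apply Lemma \ref{lem:paste} to this sequence, and then to the constant sequence with value $\varphi_j$. Together with \eqref{I01} this gives
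\[
\uH_\Theta g(z_0)\le\lim_jI^0(\varphi_j)+\eps\le\lim_j\lH_\Theta\varphi_j(z_0)+\eps\le\lH_\Theta g(z_0)+\eps.
\]
As $z_0$ and $\eps$ were arbitrary, $g$ is resolutive, and so is $1-g$.

Now let $E$ be a Borel set and $c\in(0,1)$. We consider the following game. A round starts from a node $s$ and a \emph{claim} $c_s>0$, initially the root and $c$. Player I chooses a function $a$ from the children of $s$ to $[0,1]$ with $\E_sa\ge c_s$. Player II chooses a child $s'$ with $a(s')>0$. Such a child exists because $\E_s0=0$. The next round starts from $s'$ with the claim $a(s')$. An infinite play determines a branch $\beta$, and Player I wins if $\pi(\beta)\in E$. The point $\pi(\beta)$ depends continuously on the play, so by Theorem \ref{thm:martin} one of the players has a winning strategy.

\emph{Suppose that Player I has a winning strategy.} Call a node \emph{reached} if it occurs in a play that follows the strategy. A reached node determines the play up to that point, and hence its claim. Let $\nu$ be the claim at reached nodes and $0$ at the others. Then $\nu(s)\le\E_s\nu$ for all $s$.

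The branches consisting of reached nodes form a compact set. Its image $K$ under $\pi$ is a compact subset of $E$. Every reached node lies on such a branch, so at depth $m$ its last point is within $12r_m$ of $K$. Thus Lemma \ref{lem:tree}(i) applies to every Lipschitz $\varphi$ that equals $1$ on $K$. Letting such functions decrease to $1_K$, we conclude from Lemma \ref{lem:paste} that
\begin{equation}\label{caseI}
H_\Theta1_K(z_0)\ge c-\eps.
\end{equation}

\emph{Suppose that Player II has a winning strategy.} We define \emph{accepted} nodes recursively. Each comes with a partial play that follows the strategy and ends at that node. The root is accepted. Let $s$ be an accepted node of depth $k$, with claim $c_s$. For a child $s'$ put
\[
b(s')=\inf\{a(s'):\text{$a$ is a legal move to which the strategy answers $s'$}\},
\]
with $b(s')=1$ if there is no such move.

We have $\E_sb\le c_s$. Otherwise $a=(b-\tau)_+$ would be legal for small $\tau>0$. The answer $s'$ to it would satisfy $a(s')>0$, and hence $a(s')<b(s')$, which is impossible.

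We accept those children $s'$ that are the answer to some legal move. For each of them we extend the partial play by such a move $a$ with $a(s')\le b(s')+\eps_{k+1}$. Let $\nu$ be the claim at accepted nodes and $1$ at the others. Then $\nu(s)\ge\E_s\nu-\eps_{k+1}$ for all nodes of depth $k$.

A branch of accepted nodes comes from a play that follows the strategy. So the image $F$ of the set of these branches is a compact set disjoint from $E$. By K\"onig's lemma, for each $k$ and all large $m$, every accepted node of depth $m$ has its ancestor of depth $k$ on such a branch. Its last point is then within $24r_k$ of $F$. Thus Lemma \ref{lem:tree}(ii) applies to every Lipschitz $\varphi$ that vanishes on $F$. Let $O=\partial\Theta\setminus F$, and let such functions increase to $1_O$. By Lemma \ref{lem:paste} and \eqref{I01},
\begin{equation}\label{caseII}
H_\Theta1_O(z_0)\le c+3\eps.
\end{equation}

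To conclude, note that at $z_0$
\[
\sup_KH_\Theta1_K\le\lH_\Theta1_E\le\uH_\Theta1_E\le\inf_OH_\Theta1_O.
\]
If the outer terms differed, we could choose $c$ between them and $\eps$ so small that both \eqref{caseI} and \eqref{caseII} were impossible. The stationary case follows from Remark \ref{rem:ell}.
\end{proof}

\section{Non-resolutivity}\label{s:non}

In this section $p\ne2$, and we show that Theorem \ref{thm:res} fails for functions with three values. We start with the $p$-Laplace equation in the unit disc $\D\subset\R^2$, whose boundary we identify with $\T=\R/2\pi\mathbb Z$.

The function will be built from infinitely many generations of oscillations. By compactness, an upper function follows only finitely many generations of negative values, and a lower function follows only finitely many generations of positive values. Because $p$-harmonic measure is not subadditive, the omitted generations can have a definite effect.

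The first two lemmas are in the spirit of \cite{Wo}. We include proofs for completeness.

\begin{lemma}\label{lem:M}
For $\phi\in C(\T)$ there is exactly one bounded $p$-harmonic function $v$ in $\{y>0\}$ that has the continuous boundary values $\phi(x)$. It is periodic in $x$, and there is a number $M(\phi)$ such that
\[
|v(x,y)-M(\phi)|\le Cy^{-1}\sup|\phi|.
\]
The functional $M$ is monotone and translation invariant. It satisfies $M(a+b\phi)=a+bM(\phi)$ for $a,b\in\R$, and $M(\phi)>0$ if $0\le\phi\not\equiv0$.
\end{lemma}

\begin{proof}
Let $B\ge\sup|\phi|$. Let $\overline v$ be the upper Perron solution with the value $B$ at infinity, and $\underline v$ the lower Perron solution with the value $-B$. Both are periodic and attain the values $\phi$. Every solution bounded by $B$ lies between them, and their gradients are at most $CB/y$.

Test the difference of their equations over one period with $(\overline v-\underline v-\delta)_+\zeta(y)$, where $\zeta$ decreases from $1$ to $0$ on $[R,2R]$. The terms containing $\zeta'$ are $O(R^{1-p})$. Hence $\overline v\le\underline v+\delta$ by \eqref{mono}, which proves uniqueness.

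Comparison with the solutions $a\pm\delta y$ shows that bounded periodic solutions obey the maximum principle in each half-plane $\{y>R\}$. The oscillation of $v$ on $\{y=R\}$ is at most $CR^{-1}\sup|\phi|$, and this gives $M(\phi)$ and the estimate. The remaining claims follow from uniqueness and the strong minimum principle.
\end{proof}

For $f\in C(\T)$ we write $\ell(f)=H_\D f(0)$.

\begin{lemma}\label{lem:two}
Let $F\in C(\T^2)$ and $\overline F(\theta)=M(F(\theta,\cdot))$. Then $\ell(F(\theta,N\theta))\to\ell(\overline F)$ as the integer $N$ tends to infinity.
\end{lemma}

\begin{proof}
Let $u_N$ be the solution with data $F(\theta,N\theta)$. Suppose that $\theta_N\to\theta_0$ and $N\theta_N\to s_0$ in $\T$ along a subsequence. The functions $u_N(e^{i\theta_N}(1-y/N+ix/N))$ are $p$-harmonic in discs that increase to the half-plane. They are bounded, and equicontinuous up to the boundary by the exterior ball condition. By Lemma \ref{lem:M} they converge to the solution with data $F(\theta_0,s_0+x)$. Consequently, for each $R>0$,
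\[
\limsup_{N\to\infty}\sup_\theta\bigl|u_N((1-R/N)e^{i\theta})-\overline F(\theta)\bigr|\le CR^{-1}\sup|F|.
\]
The function $\overline F$ is continuous. Compare $u_N$ with $H_\D\overline F$ in the disc of radius $1-R/N$, and let first $N$ and then $R$ tend to infinity.
\end{proof}

The next lemma is a periodic form of Theorem \ref{thm:LMW}.

\begin{lemma}\label{lem:pattern}
There is $c>0$ such that for every $\eps>0$ there are nonnegative $\alpha,\beta,\rho\in C(\T)$ with $\rho\le1$ and
\[
M(\alpha)\le\eps,\quad M(\beta)\le\eps,\quad M(\rho)\ge c,\quad\{\rho>0\}\subset\{\alpha>2\}\cup\{\beta>2\}.
\]
\end{lemma}

\begin{proof}
Call a sequence of continuous functions $\phi^j\colon\T\to[0,1]$ \emph{null} if $M(\phi^j)\to0$. It suffices to find finitely many null sequences whose maximum is not null. Indeed, there are then two such sequences, say with $M(\max\{\phi^j,\psi^j\})\ge2c$ for infinitely many $j$. For a large such $j$ we take
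\[
\alpha=2\phi^j/c,\qquad\beta=2\psi^j/c,\qquad\rho=(\max\{\phi^j,\psi^j\}-c)_+.
\]

Let $v_i^j$ be functions from Theorem \ref{thm:LMW} with $v_i^j(0,1)\to0$ as $j\to\infty$. For fixed $j$, the open subsets of $\R$ on which the lower limit of $v_i^j$ exceeds $1/2$ cover $\R$. Choose continuous $\phi_i^j$ with values in $[0,1]$, supported in these sets and in $(-1,1)$, such that $\max_i\phi^j_i=1$ on $[-1/2,1/2]$. Extend them periodically. By Lemma \ref{lem:M} their maximum is not null. It remains to show that $(\phi_i^j)_j$ is null for each $i$.

Let $u^j$ be the periodic solution with data $\phi_i^j$. Let $B^+$ be the upper half-disc of radius $3$ centered at the origin, and let $\mathcal A$ be its arc. Let $w^j$ be the solution in $B^+$ with data $\phi^j_i$ on the diameter and $0$ on $\mathcal A$. Then $0\le w^j\le2v_i^j$, so $w^j\to0$ locally uniformly by Harnack's inequality. Moreover
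\[
u^j\le w^j+\sup_{\mathcal A}u^j\quad\text{in }B^+.
\]
Let $u$ be a subsequential limit of $u^j$. The data vanish for $1<|x|<2\pi-1$. So $u$ vanishes continuously there, and the convergence is uniform on $\mathcal A$. Thus $u\le m:=\sup_{\mathcal A}u$ in $B^+$. By periodicity and the maximum principle, $u\le m$ everywhere. If $m>0$, then $m$ is attained at an interior point, which is impossible since $u$ is not constant. Hence $u=0$, and $M(\phi_i^j)\le\max_xu^j(x,1)\to0$.
\end{proof}

\begin{theorem}\label{thm:non}
Let $1<p<\infty$, $p\neq2$. There is a function $h\colon\partial\D\to\{-1,0,1\}$, the difference of two lower semicontinuous functions, that is not resolutive for the $p$-Laplace equation in $\D$. For every $n\ge2$ there are also bounded convex domains, with three-valued Borel data that are not resolutive, for the $p$-Laplace equation in $\R^n$ and for \eqref{eq} in $\R^{n+1}$.
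\end{theorem}

\begin{proof}
Put
\[
g(s)=\max\{-1,\min\{1,2\sin s\}\},\qquad g_*(s)=(2\sin s-1)_+.
\]
Then $g=1$ where $g_*>0$, and $M(g_*)>0$. Also $M(g)=0$, because $g(s+\pi)=-g(s)$. With $c$ from Lemma \ref{lem:pattern}, let
\[
\eps=cM(g_*)/20,\qquad\eps_k=2^{-k}\eps,\qquad e_k=\eps_1+\dots+\eps_k,\qquad e_0=0.
\]
Let $\alpha^k,\beta^k,\rho^k$ be the functions of that lemma for $\eps_k$. For integers $N_k$ and $N_k'$ to be chosen, put $\alpha_k(\theta)=\alpha^k(N_k\theta)$, and define $\beta_k$ and $\rho_k$ in the same way. Starting from $a_0=b_0=\gamma_0=0$, define the continuous functions
\begin{gather*}
a_k=a_{k-1}+\alpha_k,\qquad b_k=b_{k-1}+\beta_k,\qquad\xi_k=\min\{1,(\beta_k-1)_+,(2-2b_{k-1})_+\},\\
\gamma_k=\gamma_{k-1}+\xi_k\,g(N_k'\theta),\qquad f_k=\rho_k\,g_*(N_k'\theta)-4b_{k-1}.
\end{gather*}
At each point at most one $\xi_k$ is positive, so $|\gamma_k|\le1$.

\emph{Step 1: choice of the frequencies.} We arrange by induction that
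\begin{equation}\label{ind}
\ell(b_k)\le2e_k,\qquad\ell(\gamma_m+2a_k)\le4e_k\quad(0\le m\le k),\qquad\ell(f_k)\ge20\eps-9e_k.
\end{equation}
Suppose that the frequencies with index less than $k$ are fixed. By Lemma \ref{lem:two}, as $N_k\to\infty$ and for $m<k$,
\begin{align*}
\ell(b_k)&\to\ell(b_{k-1})+M(\beta^k)<2e_k,\\
\ell(\gamma_m+2a_k)&\to\ell(\gamma_m+2a_{k-1})+2M(\alpha^k)<4e_k,\\
\ell(M(g_*)\rho_k-4b_{k-1})&\to M(g_*)M(\rho^k)-4\ell(b_{k-1})>20\eps-9e_k.
\end{align*}
Fix $N_k$ so that the left-hand sides satisfy these strict inequalities. As $N_k'\to\infty$,
\[
\ell(\gamma_k+2a_k)\to\ell(\gamma_{k-1}+2a_k),\qquad\ell(f_k)\to\ell(M(g_*)\rho_k-4b_{k-1}).
\]
So \eqref{ind} holds for large $N_k'$.

Now define the open sets
\[
P_k=\{\alpha_k>1\},\quad Q_k=\{\beta_k>1\},\quad R_k=\{\beta_k>2,\ b_{k-1}<1/2,\ g_*(N_k'\theta)>0\},
\]
and let $G=\bigcup_k(P_k\cup R_k)$ and $Q=\bigcup_kQ_k$. Our function is
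\[
h=2\cdot1_G-1_{G\cup Q}.
\]
It equals $1$ on $G$, $-1$ on $Q\setminus G$, and $0$ elsewhere. Fix $\delta>0$.

\emph{Step 2: majorants.} Let $\mathsf u\ge h$ be lower semicontinuous on $\T$. The compact set $\{\mathsf u\le-\delta\}$ lies in $Q$, hence in $\bigcup_{k<m}Q_k$ for some $m$. We claim that $f_m\le\mathsf u+\delta$.

Where $b_{m-1}\ge1/2$ we have $f_m\le-1\le\mathsf u$. Where $b_{m-1}<1/2$ we have $\mathsf u>-\delta$, which settles the case $f_m\le0$. If instead $f_m>0$ at such a point, then the point lies in $P_m\cup R_m$, and $\mathsf u\ge1\ge f_m$. So $\phi^+=\max\{f_m,-1\}$ satisfies
\begin{equation}\label{up}
|\phi^+|\le1,\qquad\phi^+\le\mathsf u+\delta,\qquad\ell(\phi^+)\ge11\eps.
\end{equation}

\emph{Step 3: minorants.} Let $\mathsf v\le h$ be upper semicontinuous on $\T$. The compact set $\{\mathsf v\ge\delta\}$ lies in $\bigcup_{k\le m}(P_k\cup R_k)$ for some $m$. We claim that $\mathsf v<\gamma_m+\delta$ at every point $\theta\notin\bigcup_kP_k$.

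If $\theta\notin\bigcup_{k\le m}Q_k$, then $\gamma_m(\theta)=0$, and $\mathsf v(\theta)<\delta$ because $R_k\subset Q_k$. Suppose that $\theta\in Q_j$ with $j\le m$. If $\theta\in R_k$ for some $k$, then $k\le j$ and $\xi_k(\theta)=1$, so that $\gamma_m(\theta)=1=h(\theta)$. Otherwise $h(\theta)=-1\le\gamma_m(\theta)$. This proves the claim.

The compact set $\{\mathsf v\ge\gamma_m+\delta\}$ therefore lies in $\bigcup_{k\le m'}P_k$ for some $m'\ge m$. On that union $\gamma_m+2a_{m'}\ge1$. So $\phi^-=\min\{\gamma_m+2a_{m'},1\}$ satisfies
\begin{equation}\label{low}
|\phi^-|\le1,\qquad\phi^-\ge\mathsf v-\delta,\qquad\ell(\phi^-)\le4\eps.
\end{equation}

Apply \eqref{up} to the boundary lower limit of an arbitrary upper function, and \eqref{low} to the boundary upper limit of an arbitrary lower function. Since $\delta$ is arbitrary, the comparison principle gives
\[
\lH_\D h(0)\le4\eps<11\eps\le\uH_\D h(0).
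\]

\emph{Step 4: more variables.} Let $\Theta=\D\times(-L,L)^d$ with $L\ge1$. The last $d\ge1$ variables are the remaining space variables and, for \eqref{eq}, time. Let $f=h$ on $\partial\D\times[-L,L]^d$ and $f=0$ on the rest of $\partial\Theta$. Take $\delta=\eps/2$. By \ref{P2} there is a closed disc $\D'\subset\D$ around $0$ on which $|H_\D\phi-\ell(\phi)|\le\delta$ for all continuous $\phi$ with $|\phi|\le1$. Put $Z=\D'\times[-L/2,L/2]^d$.

Choose an upper function $u$ with $|u|\le1$ and $u\le\uH_\Theta f+\delta$ on $Z$. Let $\mathsf u(\theta)$ be the minimum of its boundary lower limit over $\{\theta\}\times[-L,L]^d$. This function is lower semicontinuous and majorizes $h$, so there is $\phi^+$ as in \eqref{up}. The function $\Phi=\Gamma(H_\D\phi^+,u+2\delta)$ is dissipative in $\Theta$ and vanishes near $\partial\D\times[-L,L]^d$.

Test \eqref{diss} with $\zeta^p$, where $\zeta$ is a cutoff function of the last $d$ variables that equals $1$ on $[-L/2,L/2]^d$ and has derivatives at most $C/L$. Young's inequality and Poincar\'e's inequality in $\D$ give $\int_Z\Phi^p\dz\le C|Z|/L$, with $C$ independent of $L$.

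At the points of $Z$ where $\uH_\Theta f\le8\eps$ we have $\Phi\ge\eps^q$. These points therefore fill a fraction at most $C'/L$ of $Z$. By the symmetric argument with \eqref{low}, so do the points where $\lH_\Theta f\ge7\eps$. For large $L$ there is thus a point at which $\lH_\Theta f<\uH_\Theta f$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKP} B. Avelin, T. Kuusi and M. Parviainen, \emph{Variational parabolic capacity}, Discrete Contin. Dyn. Syst. 35 (2015).

\bibitem{AP} B. Avelin and M. Parviainen, \emph{Wiener's criterion and resolutivity for the $p$-parabolic equation}, arXiv:2610.26466.

\bibitem{AS} B. Avelin and O. Saari, \emph{Characterizations of interior polar sets for the degenerate $p$-parabolic equation}, arXiv:1510.04515.

\bibitem{BB} A. Bj\"orn and J. Bj\"orn, \emph{Nonlinear Potential Theory on Metric Spaces}, European Mathematical Society, 2011.

\bibitem{BBGP} A. Bj\"orn, J. Bj\"orn, U. Gianazza and M. Parviainen, \emph{Boundary regularity for degenerate and singular parabolic equations}, Calc. Var. Partial Differential Equations 52 (2015).

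\bibitem{BBS} A. Bj\"orn, J. Bj\"orn and N. Shanmugalingam, \emph{The Perron method for $p$-harmonic functions in metric spaces}, J. Differential Equations 195 (2003).

\bibitem{Br} M. Brelot, \emph{Familles de Perron et probl\`eme de Dirichlet}, Acta Sci. Math. (Szeged) 9 (1939).

\bibitem{Ch} G. Choquet, \emph{Theory of capacities}, Ann. Inst. Fourier 5 (1954).

\bibitem{DiB} E. DiBenedetto, \emph{Degenerate Parabolic Equations}, Springer, 1993.

\bibitem{GKM} R. Kr. Giri, J. Kinnunen and K. Moring, \emph{Supercaloric functions for the parabolic $p$-Laplace equation in the fast diffusion case}, NoDEA Nonlinear Differential Equations Appl. 28 (2021).

\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, \emph{Nonlinear Potential Theory of Degenerate Elliptic Equations}, Oxford University Press, 1993.

\bibitem{Ke} A. S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

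\bibitem{Ki} T. Kilpel\"ainen, \emph{Potential theory for supersolutions of degenerate elliptic equations}, Indiana Univ. Math. J. 38 (1989).

\bibitem{KL} T. Kilpel\"ainen and P. Lindqvist, \emph{On the Dirichlet boundary value problem for a degenerate parabolic equation}, SIAM J. Math. Anal. 27 (1996).

\bibitem{KKKP} J. Kinnunen, R. Korte, T. Kuusi and M. Parviainen, \emph{Nonlinear parabolic capacity and polar sets of superparabolic functions}, Math. Ann. 355 (2013).

\bibitem{KiLi} J. Kinnunen and P. Lindqvist, \emph{Pointwise behaviour of semicontinuous supersolutions to a quasilinear parabolic equation}, Ann. Mat. Pura Appl. 185 (2006).

\bibitem{KKP} R. Korte, T. Kuusi and M. Parviainen, \emph{A connection between a general class of superparabolic functions and supersolutions}, J. Evol. Equ. 10 (2010).

\bibitem{LMW} J. G. Llorente, J. J. Manfredi and J.-M. Wu, \emph{$p$-harmonic measure is not additive on null sets}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 4 (2005).

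\bibitem{M1} D. A. Martin, \emph{Borel determinacy}, Ann. of Math. 102 (1975).

\bibitem{M2} D. A. Martin, \emph{The determinacy of Blackwell games}, J. Symbolic Logic 63 (1998).

\bibitem{MS} K. Moring and C. Scheven, \emph{On notions of $p$-parabolic capacity and applications}, arXiv:2409.16066.

\bibitem{PSSW} Y. Peres, O. Schramm, S. Sheffield and D. B. Wilson, \emph{Tug-of-war and the infinity Laplacian}, J. Amer. Math. Soc. 22 (2009).

\bibitem{Wo} T. H. Wolff, \emph{Gap series constructions for the $p$-Laplacian}, J. Anal. Math. 102 (2007).

\end{thebibliography}

\end{document}
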